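# Flat connections and random 3–manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected semisimple Lie group. We prove that, with probability tending to one, the fundamental group of a random Heegaard splitting of genus $g\ge3$ has an infinitesimally rigid representation with dense image in $G$. For compact $G$ we also find the order of growth of the number of components of the moduli space of flat $G$–connections: it is exponential in the length of the gluing word. Both results rest on an approximation theorem for the action of a random walk on the representation variety of the Heegaard surface.

## 1 Introduction

This article addresses two questions about a typical closed 3–manifold. Which Lie groups occur as the closure of the holonomy group of a flat connection on it? And how many such connections are there?

We first make the word "typical" precise. Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, bounding a handlebody $H$, and let $\Gamma$ be its mapping class group. Fix a finitely supported probability measure $\mu$ whose support generates $\Gamma$ as a semigroup. For independent $\phi_0,\phi_1,\dots$ with law $\mu$, set
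$$Y_n=(\phi_{n-1}\cdots\phi_0H)\cup_\Sigma H .$$
This is the model of Dunfield and Thurston [DT]. A homomorphism $\rho:\pi\to G$ will be called *dense* if its image is dense. It will be called *rigid* if $H^1(\pi;\mathfrak g_\rho)=0$, where $\mathfrak g_\rho$ is the Lie algebra of $G$ with the action $\mathrm{Ad}\circ\rho$.

For finite target groups both questions are well understood. Dunfield and Thurston showed that the number of surjections of $\pi_1Y_n$ onto a finite group has a limiting distribution, and Sawin and Wood [SW] described the large genus limit of the whole profinite completion. Dunfield [D2] has proposed the general problem of finding how other invariants of $Y_n$ are distributed. Our questions are the case of representation varieties.

For Lie groups, the known existence results mostly concern small rank. By a theorem of Maher [Ma], $Y_n$ is hyperbolic with probability tending to one, so it has a discrete representation in $SL_2(\mathbb C)$. Gauge theory produces $SU(2)$–representations under various topological hypotheses (see eg [KrM]), and Daemi, Iida and Scaduto [DIS] have extended some of this to bundles of rank three. Culler and Dunfield [CD] obtained representations in $\widetilde{SL}_2(\mathbb R)$ for intervals of Dehn fillings, and [D1] contains a large numerical census for $SL_2$. These methods do not reach an arbitrary $G$, and they do not give the growth of the number of representations of $\pi_1Y_n$.

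The analogy with random groups would suggest that there is little to find. Indeed, Kozma and Lubotzky [KL] proved that a random group of positive density has essentially no linear representations of any fixed degree. Random 3–manifolds behave in the opposite way.

**Main Theorem.** *Assume that $g\ge3$, and let $G\neq1$ be a connected semisimple Lie group.*

(1) *With probability tending to $1$ as $n\to\infty$, there is a rigid dense homomorphism $\pi_1Y_n\to G$.*

(2) *Assume that $G$ is compact, and let $N_n$ be the number of connected components of $\mathrm{Hom}(\pi_1Y_n,G)/G$. There are constants $C>c>0$ such that, with probability tending to $1$,*
$$e^{cn}\le N_n\le e^{Cn},$$
*and at least $e^{cn}$ of the components consist of dense homomorphisms.*

(3) *For $G=SU(2)$, both statements hold for $g=2$ as well.*

Three comments are in order.

(a) In (1) the group $G$ need not be linear. Applying (1) to $G^k$ gives $k$ pairwise inequivalent rigid dense homomorphisms, for any fixed $k$.

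(b) A rational homology sphere, which is what $Y_n$ typically is [DT], has no dense homomorphism to a compact connected Lie group that is not semisimple. So semisimplicity cannot be dropped. Also, for symmetric $\mu$ the volume of $Y_n$ grows linearly [V], and then (2) says that $\log N_n$ is comparable to the volume.

(c) We do not settle the case of genus two for general $G$, and we do not prove an exponential count for non-compact $G$.

The idea is to transplant representations from one fixed splitting to the random one. The trivial representation is fixed by all mapping classes, and it is a hyperbolic fixed point for the random walk. A high power of a multitwist stretches its unstable manifold along the representation variety of a prescribed handlebody, and the same holds for the stable manifold. The walk contains the required words with positive frequency. At each suitable occurrence, a rigid representation of the fixed splitting yields a homoclinic orbit.

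This is a version of Katok's construction of horseshoes [K]. However, because of the conjugation symmetry, our homoclinic intersections are never transverse in the ambient manifold. We therefore join them by minimizing an action function, in the spirit of Weinstein's treatment of clean intersections [W] and of Séré's multibump solutions [Se].

Section 2 fixes the notation. Section 3 states the approximation theorem, whose proof is postponed to Appendix A. In Section 4 we construct the fixed splitting for every $G$, and in Section 5 we prove the Main Theorem. Appendix B lists the facts about random matrices that we use.

## 2 The Heegaard surface and its representation variety

**2.1 Definitions.** Let $\Sigma'$ be $\Sigma$ minus an open disc, with a base point on the boundary. Its fundamental group $F$ is free on $a_1,b_1,\dots,a_g,b_g$, and the boundary represents $\partial=\prod[a_i,b_i]$. Put $d=\dim G$ and
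$$M=\mathrm{Hom}(F,G)=G^{2g},\qquad R=\{\rho\in M:\rho(\partial)=1\}=\mathrm{Hom}(\pi_1\Sigma,G).$$
Let $o\in M$ be the trivial homomorphism. Then $T_oM=V\otimes\mathfrak g$, where $V=H^1(\Sigma;\mathbb R)$.

The mapping class group $\Gamma'$ of $\Sigma'$ relative to its boundary surjects onto $\Gamma$. It acts on $M$ by the analytic diffeomorphisms $\psi\rho=\rho\circ\psi_*^{-1}$. These fix $o$, commute with conjugation, and preserve both $\rho(\partial)$ and the image of $\rho$. The action on $T_oM$ is given by the symplectic representation on $V$.

Two elements of $\Gamma'$ with the same image in $\Gamma$ differ on $\pi_1\Sigma$ by an inner automorphism. Hence their actions on $R$ differ by conjugation by a continuous function $R\to G$.

**2.2 Handlebodies.** For a handlebody $H_0$ bounded by $\Sigma$, let
$$L(H_0)=\mathrm{Hom}(\pi_1H_0,G)\subset R .$$
This is a closed submanifold of $M$ diffeomorphic to $G^g$, and $\psi L(H_0)=L(\psi H_0)$. Its tangent space at $o$ is $\Lambda\otimes\mathfrak g$, where $\Lambda=H^1(H_0;\mathbb R)$ is Lagrangian in $V$. If $Y=H_0\cup_\Sigma H_1$, then
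$$\mathrm{Hom}(\pi_1Y,G)=L(H_0)\cap L(H_1).$$
We write $H_{st}$ for the handlebody in which the $b_i$ bound discs.

**2.3 Dense homomorphisms.** We use two known facts. First, $\mathfrak g$ is generated by two elements [Ku]. Second, there is a neighborhood of $1\in G$ such that any elements of it whose logarithms generate $\mathfrak g$ generate a dense subgroup [BG, Theorem 2.1].

A dense subgroup contains finitely many elements near $1$ whose logarithms span $\mathfrak g$. Consequently the dense homomorphisms form an open subset of $M$.

**2.4 Rigidity as transversality.** Let $\rho\in R$ be dense, so that $H^0(\pi_1\Sigma;\mathfrak g_\rho)=0$. Near $\rho$, the set $R$ is a manifold of dimension $(2g-1)d$ with tangent space $Z^1(\pi_1\Sigma;\mathfrak g_\rho)$, see [Go].

If $\rho\in L(H_0)\cap L(H_1)$, the tangent spaces of these two submanifolds meet in $Z^1(\pi_1Y;\mathfrak g_\rho)$. This space has dimension $d+\dim H^1(\pi_1Y;\mathfrak g_\rho)$. Therefore *$\rho$ is rigid on $\pi_1Y$ if and only if $L(H_0)$ and $L(H_1)$ are transverse in $R$ at $\rho$.*

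**2.5 The symplectic form.** The cup product and the Killing form define a symplectic form $\omega$ on $H^1(\Sigma;\mathfrak g_\rho)$. The classes that extend over a given handlebody form an isotropic subspace.

For compact $G$ we need the extended moduli space [J] (see also [AMM], and [MW] for its use with Heegaard splittings). It provides a $\Gamma'$–invariant open neighborhood $M'$ of $R$ in $M$, with a $\Gamma'$–invariant symplectic form, again denoted by $\omega$. At each $\rho\in R$, this form restricts to the cup product on $Z^1(\pi_1\Sigma;\mathfrak g_\rho)$. In particular, each $L(H_0)$ is Lagrangian in $M'$.

## 3 Handlebodies under a random walk

**3.1 Notation.** Choose a lift to $\Gamma'$ of each element of $\mathrm{supp}\,\mu$. Extend $(\phi_t)$ to an independent sequence indexed by $\mathbb Z$. Let $f_t:M\to M$ be the action of the lift of $\phi_t$, and put $f_{i,j}=f_{j-1}\circ\cdots\circ f_i$. With $L=L(H)$, we have for every $0\le t\le n$
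$$\mathrm{Hom}(\pi_1Y_n,G)\cong f_{0,t}L\ \cap\ f_{t,n}^{-1}L .$$

**3.2 Domains and their copies.** A *domain* of a handlebody $H_0$ is a compact codimension zero submanifold $D\subset L(H_0)$ with the following property. For some $\psi\in\Gamma'$ with $H_0=\psi H_{st}$, there are smooth maps $X_1,\dots,X_g:D\to\mathfrak g$ such that
$$(\psi^{-1}\rho)(a_i)=\exp X_i(\rho).$$

An *$\eta$–copy* of a compact submanifold of $M$, or of $M\times M$, is the image of a smooth map that is $\eta$–close to the inclusion in a fixed $C^1$ metric.

**3.3 Lemma.** *For each domain $D$ of $H_0$ there is $T\in\Gamma'$ with the following property. Let $Z\subset M$ be a germ of submanifold at $o$ with $T_oZ\oplus T_oL(H_0)=T_oM$. Then for large $N$ there are smooth maps $\iota_N:D\to T^NZ$ which converge in $C^1$ to the inclusion of $D$.*

*Proof.* Conjugating by $\psi$, we may assume that $H_0=H_{st}$. Use the coordinates $A_i=\rho(a_i)=\exp x_i$ and $B_i=\rho(b_i)=\exp y_i$. Let $T$ be the product of twists about the $b_i$ which acts by
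$$(A_i,B_i)\mapsto(A_iB_i,B_i).$$
Since $T_oL(H_0)=\{y=0\}$, the germ $Z$ is a graph $x=\varphi(y)$ with $\varphi(0)=0$. Let $\iota_N(\rho)$ be the image under $T^N$ of the point of $Z$ with $y=X(\rho)/N$. Explicitly,
$$\iota_N=\bigl(\exp\varphi_i(X/N)\cdot\exp X_i,\ \exp(X_i/N)\bigr)_i .$$
This converges in $C^1$ to $(\exp X_i,1)_i$. $\square$

**3.4 Theorem.** *Let $D_0$ and $D_1$ be domains of handlebodies $H_0$ and $H_1$, and let $\eta>0$. There is $c_0>0$ such that, with probability tending to $1$, there are times $0<t_1<\dots<t_k<n$ with $k\ge c_0n$ and the following properties.*

(a) *For every $i$, the manifold $f_{0,t_i}L$ contains an $\eta$–copy of $D_0$.*

(b) *For every $i$, the manifold $f_{t_i,n}^{-1}L$ contains an $\eta$–copy of $D_1$.*

(c) *For every $i<k$, the graph of $f_{t_i,t_{i+1}}$ in $M\times M$ contains an $\eta$–copy of $D_1\times D_0$.*

The proof, valid for all $g\ge2$, is in Appendix A.

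## 4 Some splittings with rigid dense representations

**4.1 Lemma.** *Let $X_0,Y_0$ generate $\mathfrak g$. There is a real Lie polynomial $\ell$ in two variables such that $\ell(X_0,Y_0)=0$ and the differential $d\ell:\mathfrak g^2\to\mathfrak g$ at $(X_0,Y_0)$ is onto.*

*Proof.* Let $I$ be the ideal of Lie polynomials vanishing at $(X_0,Y_0)$. Decompose $\mathfrak g_{\mathbb C}=\bigoplus\mathfrak g_k$ into simple ideals. Let
$$E\subset\bigoplus\mathrm{Hom}(\mathfrak g_k^2,\mathfrak g_k)$$
be the complex span of the differentials $d\ell$, for $\ell\in I$.

For $\ell\in I$ and any Lie polynomial $m$ we have $d[m,\ell]=\mathrm{ad}\bigl(m(X_0,Y_0)\bigr)\circ d\ell$. Hence $E$ is a left module over the associative algebra generated by $\mathrm{ad}\,\mathfrak g_{\mathbb C}$. By Burnside's theorem this algebra is $\bigoplus\mathrm{End}(\mathfrak g_k)$. It follows that
$$E=\bigoplus\mathrm{Hom}(\mathfrak g_k^2/K_k,\ \mathfrak g_k),$$
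where $K_k$ is the common kernel of the $d\ell$ in $\mathfrak g_k^2$.

A vector $v\in K_k$ gives a well-defined derivation $m(X_0,Y_0)\mapsto dm(v)$ of $\mathfrak g_{\mathbb C}$. This derivation is inner, so $v=([Z,X_0],[Z,Y_0])$ for some $Z\in\mathfrak g_k$. Thus $\dim K_k\le\dim\mathfrak g_k$, and $E$ contains a surjection. Surjectivity is a Zariski open condition, so it holds for some real $\ell\in I$. $\square$

**4.2 Lemma.** *Every neighborhood of $1\in G$ contains elements $A,B$ which generate a dense subgroup and have the following property. For some group word $w$ one has $w(A,B)=1$, and $w:G^2\to G$ is a submersion at $(A,B)$.*

*Proof.* Write $\ell=\sum c_j\ell_j$, where $\ell_j$ is a bracket monomial of degree $e_j\ge1$. Let $w_j$ be the corresponding iterated group commutator. By the Campbell–Hausdorff formula,
$$\log w_j(e^{\varepsilon X},e^{\varepsilon Y})=\varepsilon^{e_j}\bigl(\ell_j(X,Y)+O(\varepsilon)\bigr).$$
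Here and below the error is measured in $C^1$ on compact sets. Put $w=\prod w_j^{n_j}$ with $n_j=\lfloor c_j\varepsilon^{1/2-e_j}\rfloor$. Then
$$\varepsilon^{-1/2}\log w(e^{\varepsilon X},e^{\varepsilon Y})=\ell(X,Y)+O(\varepsilon^{1/2}).$$
By 4.1, for small $\varepsilon$ the left hand side has a regular zero $(X,Y)$ close to $(X_0,Y_0)$. This pair still generates $\mathfrak g$. Take $A=e^{\varepsilon X}$ and $B=e^{\varepsilon Y}$, and use 2.3. $\square$

**4.3 Proposition.** *Assume $g\ge3$ and put $H_0=H_{st}$. Let $\rho\in L(H_0)$ send $(a_1,\dots,a_g)$ to $(A,B,1,\dots,1)$, with $A,B$ as in 4.2. There is $\psi\in\Gamma'$ fixing $\rho$ such that $\rho$ is rigid on the fundamental group of $Y=H_0\cup_\Sigma\psi H_0$.*

*Proof.* For $3\le i\le g$, let $\gamma_i\subset\Sigma'$ be a simple closed curve representing $a_i$. Consider the automorphism of $\pi_1H_0$ which sends $a_3$ to $a_3w(a_1,a_2)$ and fixes the other generators. It is a product of Nielsen moves, so it is induced by a composition of handle slides. Applying this homeomorphism to $\gamma_3$, we obtain a simple closed curve $\gamma_2\subset\Sigma'$ which represents $a_3w$ in $\pi_1H_0$. Thus $\rho(\gamma_i)=1$ for $2\le i\le g$.

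Evaluation of cocycles on $\gamma_i$ defines linear maps $v_i:H^1(\Sigma;\mathfrak g_\rho)\to\mathfrak g$. The isotropic subspace $P=H^1(H_0;\mathfrak g_\rho)$ has dimension $(g-1)d$. On it,
$$v_2(z)=z(a_3)+z(w),\qquad v_i(z)=z(a_i)\quad(i\ge3).$$
The value $z(w)$ depends only on $z(a_1)$ and $z(a_2)$, and by 4.2 it can be prescribed arbitrarily. So $(v_2,\dots,v_g):P\to\mathfrak g^{g-1}$ is onto, and hence is an isomorphism.

The Dehn twist $\tau_i$ about $\gamma_i$ fixes $\rho$. The local system is trivial near $\gamma_i$, so the Picard–Lefschetz formula applies. It says that $\tau_i$ acts on $H^1(\Sigma;\mathfrak g_\rho)$ as $1+N_i$, where
$$N_i^2=0,\qquad \omega(N_iz,z')=\pm\langle v_i(z),v_i(z')\rangle .$$

For $r=(r_2,\dots,r_g)$ put $\Psi_r=\prod(1+r_iN_i)$. Let $\Delta(r)$ be the determinant of the bilinear form $\omega(\Psi_rz,z')$ on $P$. This form vanishes at $r=0$, and its linear part in $r$ is $\sum\pm r_i\langle v_i(z),v_i(z')\rangle$. So $\Delta$ is a polynomial whose lowest order term is a non-zero multiple of $\prod r_i^{\,d}$.

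Choose integers $r_i$ with $\Delta(r)\ne0$, and set $\psi=\prod\tau_i^{r_i}$. Then $P\cap\Psi_rP=0$. Since $H^1(\pi_1Y;\mathfrak g_\rho)$ injects into this intersection, it vanishes. $\square$

**4.4 Models.** A *model* is a triple $(H_0,H_1,\mathcal O)$, where $\mathcal O\subset L(H_0)\cap L(H_1)$ is a compact set of rigid dense homomorphisms. We require that $\mathcal O$ lie in the interior of a domain $D_0$ of $H_0$, and in the interior of a domain $D_1$ of $H_1$.

For $g\ge3$, Proposition 4.3 gives a model with $H_1=\psi H_0$ and $\mathcal O=\{\rho\}$. Indeed, $A$ and $B$ are close to $1$, so a small ball $D_0$ around $\rho$ is a domain, and we take $D_1=\psi D_0$.

If $G$ is compact, apply 4.3 to $G\times G$. The two components of $\rho$ are rigid and dense. They are not conjugate, because $\rho$ is dense. The logarithm is smooth on a conjugation invariant neighborhood of $1$, and $\psi$ fixes both conjugacy classes pointwise. So we get a model in which *$\mathcal O$ is a union of two conjugacy classes*.

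**4.5 The case $g=2$, $G=SU(2)$.** The Brieskorn sphere $\Sigma(2,3,7)$ has a splitting of genus two. It has two conjugacy classes of irreducible $SU(2)$–representations, and both are rigid [FS].

Their images in $SO(3)$ are non-trivial quotients of the $(2,3,7)$ triangle group. Such a quotient is perfect and contains an element of order $7$, so it lies in no proper closed subgroup. Hence both representations are dense.

Since the images are non-abelian, no free generator of either handlebody is sent to $-1$. The logarithm is smooth on $SU(2)\setminus\{-1\}$. Thus we again have a model with two conjugacy classes.

## 5 Proof of the Main Theorem

The arguments of this section use the genus only through the existence of a model. By 4.5 they therefore prove part (3) too.

**5.1 Existence.** Take a model and a point $\rho\in\mathcal O$. By 2.4, the domains $D_0$ and $D_1$ are transverse in $R$ at $\rho$. For small $\eta$, any $\eta$–copies of them inside $R$ still meet transversally at some point $\rho'$ close to $\rho$. By 2.3, $\rho'$ is dense.

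Apply 3.4(a) and (b) at the time $t_1$. The two copies have codimension zero in $f_{0,t_1}L$ and $f_{t_1,n}^{-1}L$. Hence these manifolds are transverse in $R$ at $\rho'$. By 2.4, $\rho'$ is a rigid dense homomorphism of $\pi_1Y_n$. This proves (1).

**5.2 Coordinates near $\mathcal O$.** From now on $G$ is compact and $\mathcal O$ consists of two conjugacy classes. Each is diffeomorphic to $G/Z(G)$, so $H^1(\mathcal O;\mathbb R)=0$. Write $L_j=L(H_j)$. By 2.4, $TL_0\cap TL_1=T\mathcal O$ along $\mathcal O$.

Choose an almost complex structure $J$ compatible with $\omega$. At each point of $\mathcal O$ there is an orthonormal basis $(e_j)$ of $TL_0$ such that $TL_1$ is spanned by vectors $e^{J\vartheta_j}e_j$ with $0\le\vartheta_j<\pi$. The number of vanishing angles is constant. So by compactness there is $\beta>0$ with $\vartheta_j\le\pi-2\beta$ throughout.

The bundle $e^{J(\pi-\beta)}TL_0$ is a Lagrangian complement of $TL_0$. With respect to it, $TL_1$ is the graph of a semidefinite quadratic form with kernel $T\mathcal O$. Changing the sign of $\omega$ if necessary, we may assume that this form is non-negative.

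By Weinstein's neighborhood theorem, identify a neighborhood of $L_0$ with a neighborhood of the zero section of $T^*L_0$, so that the chosen complement becomes vertical. Let $U$ be a small closed tubular neighborhood of $\mathcal O$ in $L_0$. Over $U$, the part of $L_1$ near $\mathcal O$ is the graph of $dh$, where $h$ has a minimum along $\mathcal O$ which is non-degenerate in the normal directions.

Let $\xi$ be the outward radial vector field of $U$. After shrinking $U$, we may assume the following.

- For some $\kappa>0$ one has $dh(\xi)\ge\kappa$ on $\partial U$.
- The set $U$ lies in the interior of $D_0$, and the graph of $dh$ over $U$ lies in the interior of $D_1$.
- All points of $U$ are dense homomorphisms.

**5.3 The action function.** Apply Theorem 3.4 with a small $\eta$, which depends only on the data of 5.2. The copies it provides then contain graphs over $U$, respectively over $U\times U$, uniformly close to the unperturbed ones.

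These graphs are Lagrangian. Indeed, they have codimension zero in a handlebody variety or in the graph of a symplectomorphism. Since $H^1(U;\mathbb R)=0$, they have generating functions. Thus there are functions $s_0,s_k$ on $U$ and $s_1,\dots,s_{k-1}$ on $U\times U$ such that
$$\begin{aligned}
\{(q,-ds_0)\}&\subset f_{0,t_1}L,\\
\bigl\{\bigl((q,\ dh+\partial_1s_i),\ (q',-\partial_2s_i)\bigr)\bigr\}&\subset\mathrm{graph}(f_{t_i,t_{i+1}}),\\
\{(q,\ dh+ds_k)\}&\subset f_{t_k,n}^{-1}L .
\end{aligned}\tag{$*$}$$
We take $\eta$ so small that each partial differential of each $s_i$ has absolute value less than $\kappa/2$ on $\xi$, and that the first set in $(*)$ consists of dense homomorphisms.

Define $S:U^k\to\mathbb R$ by
$$S(q_1,\dots,q_k)=s_0(q_1)+\sum_{i=1}^k h(q_i)+\sum_{i=1}^{k-1}s_i(q_i,q_{i+1})+s_k(q_k).$$
The sets $(*)$ assign to each $q_i$ an incoming and an outgoing covector, and $\partial_{q_i}S$ is their difference. So a critical point of $S$ gives points $x_1,\dots,x_k\in M$, lying over $q_1,\dots,q_k$, with
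$$x_1\in f_{0,t_1}L,\qquad x_{i+1}=f_{t_i,t_{i+1}}(x_i),\qquad x_k\in f_{t_k,n}^{-1}L .$$
Then $x_1$ is a dense homomorphism of $\pi_1Y_n$, and it determines the critical point.

**5.4 The lower bound.** If $q_i\in\partial U$, then $\partial_{q_i}S(\xi)>0$. Hence $S$ has no critical point on the boundary of $U^k$, and on each of the $2^k$ components of $U^k$ it attains its minimum in the interior.

The critical points in each component therefore give a non-empty compact subset of $\mathrm{Hom}(\pi_1Y_n,G)$. These $2^k$ subsets are disjoint.

They are also open. Over the interior of $U$, each set in $(*)$ is open in the manifold on its right. So any homomorphism sufficiently close to one coming from a critical point comes from a nearby critical point.

Thus $\mathrm{Hom}(\pi_1Y_n,G)$ has at least $2^k\ge2^{c_0n}$ components consisting of dense homomorphisms. As $G$ is connected, the quotient by conjugation has the same components.

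**5.5 The upper bound.** The group $\pi_1Y_n$ has a presentation with $g$ generators and $g$ relators of length at most $e^{C_1n}$. Realize $G$ as a real algebraic subgroup of an orthogonal group. Then $\mathrm{Hom}(\pi_1Y_n,G)$ is defined in a fixed $\mathbb R^m$ by polynomials of degree at most $\delta=O(e^{C_1n})$. By [Mi] it has at most $\delta(2\delta-1)^{m-1}$ components. This completes the proof of (2). $\square$

## Appendix A The proof of the approximation theorem

We prove Theorem 3.4. The proof has two parts. First we describe the orbits that stay close to $o$, using a boundary value problem of the kind introduced by Shilnikov [Sh]. Then we insert the twists of Lemma 3.3 into the walk.

We use the splittings $E^s_t\oplus E^u_t$, the norms $\|\cdot\|_t$, the complex unit balls $B_t=B_t^s\times B_t^u$ and the constant $\theta<1$ of B.2. All constructions are measurable in the sequence $(\phi_t)$.

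**A.1 Lemma.** *Let $-\infty\le i<j\le\infty$. Prescribe $s\in B_i^s$ if $i$ is finite, and $u\in B^u_j$ if $j$ is finite. Then there is a unique orbit $z_t\in B_t$ between the times $i$ and $j$ with $z_i^s=s$ and $z_j^u=u$. It is holomorphic in the data, and real for real data.*

*Suppose that $j$ is finite. Then two such orbits with the same $s$ differ at time $t$ by at most $2\theta^{j-t}$. Similarly, if $i$ is finite, two such orbits with the same $u$ differ by at most $2\theta^{t-i}$. A condition at an infinite end is void.*

*Proof.* With the notation of B.2, the orbit equations are
$$z_{t+1}^s=A_tz_t^s+q_t^s(z_t),\qquad z_t^u=A_t^{-1}\bigl(z^u_{t+1}-q^u_t(z_t)\bigr).$$
Together with the boundary data, their right hand sides define a self-map of $\prod B_t$. It contracts the supremum norm by the factor $\theta$. Its fixed point is the uniform limit of the iterates, which gives the first assertions.

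For two orbits with the same $s$, put $m_t=\sup_{r\le t}\|z_r-z_r'\|_r$. The equations give $m_t\le\theta m_{t+1}$ for $t<j$, and $m_j\le2$. For the other estimate, use the supremum over $r\ge t$ in the same way. $\square$

**A.2 The local stable and unstable manifolds.** For $j=\infty$ write $z_i=\sigma^+_i(s)$, and for $i=-\infty$ write $z_j=\sigma^-_j(u)$.

Comparison with the zero orbit shows that these half-infinite orbits are within $2\theta^m$ of $o$ after $m$ steps. Since $\rho(\partial)$ is constant along an orbit, their real points lie in $R$. The derivatives of these orbits at zero data are bounded solutions of the linearized equation. So $d\sigma_i^+(0)$ and $d\sigma_j^-(0)$ are the inclusions of $E_i^s$ and $E_j^u$.

For finite $i<j$, Lemma A.1 gives
$$\|z_i(s,u)-\sigma_i^+(s)\|_i\le2\theta^{j-i},\qquad\|z_j(s,u)-\sigma_j^-(u)\|_j\le2\theta^{j-i}.\tag{1}$$
By Cauchy's inequality, the first derivatives of these differences are at most $4\theta^{j-i}$ on the balls of radius $1/2$.

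**A.3 Inserting the twists.** Let $T_0,T_1$ be given by Lemma 3.3 for $D_0,D_1$. By B.1, almost surely that lemma applies to $D_0$ with the real germ of $\sigma_0^-$, and to $D_1$ with the real germ of $\sigma_0^+$.

Fix $N$ so large that, for a set of sequences of positive probability, there are maps $\iota_0:D_0\to R$ and $\iota_1:D_1\to R$ with the following properties. They are $\eta/2$–close to the inclusions, and
$$T_0^{-N}\iota_0(D_0)\subset\sigma_0^-(B_0^u),\qquad T_1^{-N}\iota_1(D_1)\subset\sigma_0^+(B_0^s).$$

Choose words $W_0,W_1$ in $\mathrm{supp}\,\mu$ whose compositions are the images of $T_0^N$ and $T_1^{-N}$ in $\Gamma$. Replace each of these sequences by
$$(\dots,\phi_{-2},\phi_{-1},W_0\ |\ W_1,\phi_0,\phi_1,\dots),$$
where the bar marks the time $0$. This operation multiplies probabilities by a positive constant. So the new sequences form a set of positive probability, and B.2 applies to almost all of them.

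Consider a new sequence. By 2.1, the backward orbit of a point of $\iota_0(D_0)$, once past $W_0$, is conjugate to a backward orbit in the old local unstable manifold. The conjugating elements stay in a compact subset of $G$. Hence at time $-m$ these orbits are at Euclidean distance $O(\theta^m)$ from $o$, uniformly. The same holds for the forward orbits of $\iota_1(D_1)$.

By B.2(i), there is an $m$ such that all these orbits lie in the balls $\frac12B_t$ of the new sequence for $|t|\ge m$. The uniqueness in A.1 then gives
$$\iota_0=f_{-m,0}\circ\sigma^-_{-m}\circ\mathbf u,\qquad \iota_1=f_{0,m}^{-1}\circ\sigma^+_m\circ\mathbf s .\tag{2}$$
Here $\mathbf u:D_0\to\frac12B^u_{-m}$ is the unstable component of $f_{-m,0}^{-1}\circ\iota_0$, and $\mathbf s:D_1\to\frac12B_m^s$ is the stable component of $f_{0,m}\circ\iota_1$. Both maps are smooth and real.

We pass to a subset $\mathcal E$, of probability $p>0$, on which $m$ is constant and the derivatives of $\mathbf u,\mathbf s$ are uniformly bounded in the norms $\|\cdot\|_{\mp m}$. Call a time $t$ *marked* if the sequence shifted by $t$ belongs to $\mathcal E$.

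**A.4 Verification of 3.4(c).** Let $t<t'$ be marked, with $t'-t>2m$. Put $i=t+m$ and $j=t'-m$. For $(x,y)\in D_1\times D_0$, take the orbit of A.1 with data $\mathbf s(x)$ and $\mathbf u(y)$, where $\mathbf s$ belongs to $t$ and $\mathbf u$ to $t'$. The map
$$(x,y)\longmapsto\bigl(f_{t,i}^{-1}(z_i),\ f_{j,t'}(z_j)\bigr)$$
takes values in the graph of $f_{t,t'}$.

The maps $f_{t,i}$ and $f_{j,t'}$ range over a finite set, and the norms $\|\cdot\|_t$ dominate the Euclidean norm. So by (1), its $C^1$ version, and (2), this map is within $O(\theta^{t'-t})$ of $\iota_1\times\iota_0$ in $C^1$. The implied constant is not random. Hence there is a non-random $Q$ such that the image is an $\eta$–copy of $D_1\times D_0$ whenever $t'-t\ge Q$.

**A.5 Verification of 3.4(a) and (b).** By B.1, almost surely $T_oL$ is transverse to the stable space at time $0$. Near $o$, the complexification of $L$ is then a holomorphic graph $z^s=\varphi(z^u)$ with $\varphi(0)=0$.

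For the orbits of A.1 between the times $0$ and $j$, consider the map
$$s\longmapsto\varphi\bigl(z_0^u(s,u)\bigr).$$
By (1), as $j\to\infty$ it converges near $s=0$, uniformly in $u$, to $s\mapsto\varphi(\sigma_0^+(s)^u)$. By A.2 this limit vanishes to second order at $0$.

So there are $r>0$ and an almost surely finite $j_0$ such that, for $j\ge j_0$, the map sends the ball of radius $r$ into the ball of radius $r/4$. By Cauchy's inequality it contracts the ball of radius $r/2$. Its fixed point $s(u)$ is holomorphic in $u$, and real for real $u$.

The holomorphic map $u\mapsto z_j(s(u),u)$ is within $2\theta^j$ of $\sigma_j^-$, and it sends real points into $f_{0,j}L$. If $t$ is marked, take $j=t-m$ and compose with $\mathbf u$ and $f_{j,t}$, as in A.4. We conclude that $f_{0,t}L$ contains an $\eta$–copy of $D_0$ for every marked $t\ge Q_-$, where $Q_-$ is almost surely finite.

Exchanging the roles of stable and unstable, we find that $f_{t,n}^{-1}L$ contains an $\eta$–copy of $D_1$ for every marked $t\le n-Q_+(n)$. By stationarity, the law of the almost surely finite variable $Q_+(n)$ does not depend on $n$.

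With probability tending to $1$, both $Q_-$ and $Q_+(n)$ are less than $n/3$. By the ergodic theorem, with probability tending to $1$ the interval $[n/3,2n/3]$ contains at least $pn/4$ marked times. Keeping every $Q$–th of them proves Theorem 3.4. $\square$

## Appendix B Facts about random products of symplectic matrices

**B.1 Hyperbolicity and transversality.** The image of $\mathrm{supp}\,\mu$ generates $Sp_{2g}(\mathbb Z)$, which is Zariski dense in $Sp(V)$. By the theorems of Guivarc'h–Raugi and Gol'dsheid–Margulis, no Lyapunov exponent of the walk on $V$ is zero (see [BQ, Chapter 10]). So Oseledets' theorem gives, almost surely, invariant splittings $V=V_t^s\oplus V_t^u$ into a contracting and an expanding Lagrangian.

*Each of $V^s_t$ and $V^u_t$ is almost surely transverse to any fixed Lagrangian.* Indeed, their laws are stationary measures, for the reversed walk and for the walk respectively, on the projective space of the primitive part of $\bigwedge^gV$. This representation is strongly irreducible. Hence stationary measures give no mass to hyperplanes [BL, Proposition III.2.3]. The Lagrangians not transverse to a fixed one lie in a hyperplane.

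**B.2 Adapted norms.** Use exponential coordinates at $o$, and fix a Euclidean norm $|\cdot|$. The finitely many maps $f_t$ extend holomorphically to a neighborhood of $0$ in $V\otimes\mathfrak g_{\mathbb C}$. Write
$$f_t(z)=A_tz+q_t(z),\qquad q_t(0)=0,\qquad |dq_t(z)|\le C_0|z| ,$$
and put $E_t^{s}=V_t^{s}\otimes\mathfrak g_{\mathbb C}$ and $E_t^{u}=V_t^{u}\otimes\mathfrak g_{\mathbb C}$.

There are constants $\lambda,\varepsilon>0$ with $\theta=\lambda+\varepsilon<1$, and stationary random norms $\|z\|_t=\max(\|z^s\|_t,\|z^u\|_t)$, such that almost surely the following hold.

(i) One has $|z|\le\|z\|_t\le K_t|z|$, where $\theta^{|t|}K_t\to0$ as $|t|\to\infty$.

(ii) The maps $A_t|E^s_t$ and $A_t^{-1}|E^u_{t+1}$ have norm at most $\lambda$.

(iii) The map $q_t$ is defined and $\varepsilon$–Lipschitz on the unit ball $B_t$, from $\|\cdot\|_t$ to $\|\cdot\|_{t+1}$.

These are Pesin's charts, and we recall how they are obtained. Let $\chi>0$ be smaller than every positive exponent. For any $\delta>0$, the Oseledets–Pesin reduction [KM] gives stationary norms $\|\cdot\|'_t$ of the above maximum type which satisfy (ii) with the constant $e^{-\chi}$. They also satisfy
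$$|z|\le\|z\|_t'\le K'_t|z|,\qquad K'_{t\pm1}\le e^\delta K'_t .$$

Put $\|\cdot\|_t=C_2K'_t\|\cdot\|'_t$. Then (ii) holds with $\lambda=e^{\delta-\chi}$, and (iii) holds with $\varepsilon=C_0e^{2\delta}/C_2$. Moreover $K_t=C_2(K'_t)^2=O(e^{2\delta|t|})$. It remains to take $\delta$ small and $C_2$ large, so that $\theta e^{2\delta}<1$.
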